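\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs,stmaryrd,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\F}{\mathcal F}
\newcommand{\p}{\mathbb P}
\newcommand{\q}{\mathbb Q}
\newcommand{\Hs}{\mathbb H}
\newcommand{\LL}{\mathbf L}
\newcommand{\En}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\Ob}{\mathcal O}
\newcommand{\Tr}{\mathcal T}
\newcommand{\ex}{\mathfrak e}
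\newcommand{\dd}{\mathrm d}
\newcommand{\im}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\si}{\mathscr T_{\mathrm{Sin}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\allowdisplaybreaks

\begin{document}

\title[Regularity at fixed times with transport noise]{Regularity at fixed times for 3D Navier-Stokes equations with transport noise: Pressure, hypoellipticity, and the strong Feller property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the 3D Navier-Stokes equations (NSEs) on the torus with a non-degenerate, energy-conserving transport noise, such as a Kraichnan noise of arbitrary roughness and arbitrarily small intensity. The set of singular times, in the probabilistic sense of Agresti, is known to have Hausdorff dimension at most $1/2$. We prove that, for the solutions obtained by Leray's regularization, it contains no positive time. In other words, for all data of finite energy, each fixed $t>0$ is almost surely a time of regularity.

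We also show that these solutions are Markov processes whose transition probabilities are, away from the state of rest, H\"older continuous in total variation. Under any non-zero smooth steady force they are strong Feller and exponentially mixing. No additive noise is present. The source of the smoothing is the pressure: because of its non-locality, commutators of at most six projected transport operators reach every direction tangent to an energy sphere, at polynomial cost.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Global weak solutions of the 3D Navier-Stokes equations (NSEs) have been available since the work of Leray \cite{Leray}, and they exist for many stochastic versions of the equations as well. Partial regularity theory bounds the set on which they may fail to be regular. Regularization by noise asks whether randomness makes this set smaller than the deterministic theory predicts.

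For multiplicative noise, the first of these questions was taken up by Agresti \cite{A26}. He calls a deterministic time $t_0>0$ \emph{regular} if, with probability arbitrarily close to one, the solution is regular on a stochastic interval containing $t_0$. He proves that the set $\si$ of the remaining, \emph{singular}, times has zero $1/2$-dimensional Hausdorff measure. This is the bound of Leray and Scheffer \cite{Leray,Scheffer}, and its proof applies equally when the noise vanishes.

Here we address the second question. We show that a non-degenerate transport noise, however weak, removes all positive times from $\si$ for Leray's solutions. The introduction is organized as follows:
\begin{itemize}
\item Subsection \ref{ss:results} -- Absence of singular times, strong Feller property and exponential mixing for the 3D NSEs with transport noise.
\item Subsection \ref{ss:strategy} -- The estimate behind these results, and the role of the pressure in its proof.
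\end{itemize}

\subsection{3D Navier-Stokes equations with non-degenerate transport noise}
\label{ss:results}
On $\T^3=\R^3/\mathbb Z^3$, we consider velocity fields of zero mean solving
\begin{equation}
\label{eq:NS}
\partial_t u=\Delta u-\nabla p-(u\cdot\nabla)u+f+\sum_{n\geq1}\big[(\sigma_n\cdot\nabla)u-\nabla\widetilde p_n\big]\circ\dot W^n,\qquad \nabla\cdot u=0.
\end{equation}
The $W^n$ are independent Brownian motions, the $\sigma_n$ are divergence-free, and $f$ is a smooth steady force, possibly zero. The main example is the Kraichnan noise
\begin{equation}
\label{eq:Kraichnan}
\sigma_n=\kappa_0\,|k_n|^{-3/2-\g_0}e_n,\qquad \kappa_0>0,\ \g_0>0,
\end{equation}
where $(e_n)_n$ is the real trigonometric basis of divergence-free fields and $k_n$ is the wave vector of $e_n$. Both $\kappa_0$ and $\g_0$ are arbitrary, so the Kolmogorov spectrum is included. Any positive viscosity is reduced to one by rescaling. The general hypothesis is Assumption \ref{ass:noise}.

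\subsubsection{Physical motivations and related literature}
Transport noise models the advection of the resolved velocity by unresolved turbulent scales \cite{MR04}. It does no work on the fluid, so \eqref{eq:NS} has the deterministic energy balance. Global martingale solutions go back to \cite{FG95,MR05}, and local strong solutions with rough coefficients were constructed in \cite{AV24}. Two kinds of regularization results are relevant to us.

The first concerns noises that force the directions of the phase space directly, typically additive ones. Flandoli and Romito \cite{FR02} proved that \emph{stationary} solutions are almost surely free of singularities at each fixed time. Da Prato and Debussche \cite{DPD03}, Debussche and Odasso \cite{DO06}, and Flandoli and Romito \cite{FR08} constructed Markov solutions with the strong Feller property. Exponential mixing was proved in \cite{Od07}, and finitely many unforced modes are allowed in \cite{RX11}. These strong Feller results rest on inverting the covariance of the noise, at least on high modes. This is not available for \eqref{eq:NS}, where the noise is orthogonal to $u$ and degenerates together with $\nabla u$.

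The second concerns transport noise of \emph{large intensity and high frequency}. Following Flandoli and Luo \cite{FL21}, Agresti \cite{A26b} proved that \eqref{eq:NS} has a global smooth solution with high probability, if the noise is chosen according to the size of the data and the admitted probability of failure. Ye \cite{Ye26} extended this to data in $H^{1/2}$. In \cite{GGM26}, a suitable transport noise yields unique ergodicity by driving a scalar equation to its uniform state. In the present paper the noise is fixed and may be weak, the data are arbitrary in $L^2$, and the regularity statement has probability one.

\subsubsection{Main results}
By a \emph{Leray solution} we mean a limit in law of solutions of Leray's regularization of \eqref{eq:NS}, see Definition \ref{def:Leray}. These exist for every initial law on $L^2$. They are the solutions constructed in \cite[Proposition 5.3]{A26}.

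\begin{theorem}[Informal version of Theorems \ref{t:singular}, \ref{t:Feller} and \ref{t:mixing}]
\label{t:intro}
Let $u$ be a Leray solution of \eqref{eq:NS} with the noise \eqref{eq:Kraichnan}.
\begin{enumerate}[{\rm(1)}]
\item {\rm(No singular times)} $\si=\{0\}$. In particular, for every $t_0>0$, almost surely $u$ is regular in a neighbourhood of $\{t_0\}\times\T^3$.
\item {\rm(Continuous dependence)} $u$ is a Markov process. For some $\theta>0$, its transition probabilities satisfy, for all $x,y\in H^1$ with $x\neq0$, $t>0$ and $r\geq0$,
$$
\tv\big(P_t(x,\cdot),P_{t+r}(y,\cdot)\big)\leq \frac{C_x}{t\wedge1}\,\big(\|x-y\|_{L^2}+r\big)^\theta.
$$
\item {\rm(Mixing)} If $f\neq0$, then $(P_t)_t$ is strong Feller, has a unique invariant probability measure, and converges to it exponentially fast in total variation.
\end{enumerate}
\end{theorem}

The time $0$ is singular by convention. Part (1) replaces the dimension bound of \cite[Theorem 5.5]{A26} by the best possible statement. For these noises and solutions it also settles the question, left open in \cite{A26}, of bounding the Minkowski dimension of $\si$. The estimate in (2) holds for all times, including those beyond a possible blow-up. Parts (2) and (3) carry the theory of \cite{DPD03,DO06,FR08} over to pure transport noise, for which we know of no earlier strong Feller result.

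\subsection{Hypoellipticity and the role of the pressure}
\label{ss:strategy}
Everything follows from the estimate in (2) for the regularized equations, with constants independent of the regularization (Theorem \ref{t:TV}). For instance, the energy balance gives $H^1$-regularity at almost all times, and continuity of the law in total variation transfers regularity to all times. The proof of the estimate has three parts.

\smallskip
\emph{Commutators (Section \ref{s:pressure}).} Let $B_\sigma=\p[(\sigma\cdot\nabla)\,\cdot\,]$, where $\p$ is the Helmholtz projection. Without $\p$, commutators of these operators would again be transport operators. With $\p$ they are not, and the defect is the curvature of Arnold's metric \cite{Arnold}. In particular, operators attached to disjoint balls do not commute, because they interact through the pressure. We deduce, in quantitative form, that a field orthogonal to $Av$ for all commutators $A$ of length at most six is parallel to $v$.

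\smallskip
\emph{Controllability (Section \ref{s:control}).} We show that the linearized equation is approximately controllable at polynomial cost. The direction of $u$ itself is reached through the viscosity. As in the work of Hairer and Mattingly \cite{HM06,HM11}, we argue on the adjoint equation with a version of Norris' lemma \cite{Norris}. Since the coefficients are only H\"older continuous, we prove a version that relies on energy estimates alone.

\smallskip
\emph{Coupling (Section \ref{s:coupling}).} The control anticipates the noise. We therefore compute it from all but a small independent fraction of the noise, and shift only that fraction. This brings two solutions from distance $R$ to distance $R^{1+c}$, within a time and with a failure probability that are powers of $R$. Iteration makes them meet in finite time. Coupling by linearized control is used in \cite{KNS20} to obtain mixing in weaker metrics, and the iteration is in the spirit of Lebeau and Robbiano \cite{LR95}.

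\subsection{Pathwise regularity and other noises}
Theorem \ref{t:intro} does not assert global regularity of paths, or uniqueness. The null set in (1) depends on $t_0$, so singularities at random times are not excluded. As in \cite{DPD03}, the semigroup may depend on the approximating sequence. We do not treat Leray-Hopf solutions that are not Leray solutions, nor noise of Lie type. Finally, if the $\sigma_n$ vanish or are constant in space, (1) amounts to global regularity for the deterministic NSEs. This explains the presence of a non-degeneracy assumption.

\subsection{Notation}
We write $a\lesssim b$ if $a\leq Cb$, with subscripts to display dependences. The spaces $\Hs^{r,q}$ and $\mathbb B^r_{q,p}$ consist of the divergence-free fields of zero mean in the Bessel-potential and Besov spaces on $\T^3$. We set $\Hs^r=\Hs^{r,2}$, $\|v\|_r=\|(-\Delta)^{r/2}v\|_{L^2}$, $H=\Hs^0$ and $\|\cdot\|=\|\cdot\|_0$. We also use
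$$
X=\mathbb B^{1/4}_{4,8/3},\qquad Y=\Hs^{1/8,4},\qquad\text{so that}\qquad \Hs^1\hookrightarrow X\hookrightarrow Y\hookrightarrow L^4\cap\Hs^{1/8}.
$$
Closed balls of $X$ are compact in $H$. The orthonormal basis $(e_n)_n$ of $H$ is ordered by frequency, and $\Pi_N$ is the projection onto frequencies at most $N$. For a time interval $I$, let $\|z\|_{\En(I)}^2=\sup_I\|z\|^2+\int_I\|z\|_1^2\,\dd t$. Ladyzhenskaya's inequality $\|z\|_{L^4}\lesssim\|z\|^{1/4}\|z\|_1^{3/4}$ gives
\begin{equation}
\label{eq:Lady}
\|z\|_{L^{8/3}(I;L^4)}\lesssim\|z\|_{\En(I)}.
\end{equation}
Finally, $\tv(\mu,\nu)=\sup_A|\mu(A)-\nu(A)|$. Filtrations satisfy the usual conditions, and $\E_t=\E[\,\cdot\,|\F_t]$.

\section{Preliminaries}

\subsection{It\^o formulation and Leray solutions}
The following is assumed throughout.

\begin{assumption}[Noise and force]
\label{ass:noise}
The fields $\sigma_n$ and $f$ are deterministic and independent of time, and $f\in H$ is smooth. Moreover:
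\begin{enumerate}[{\rm(1)}]
\item {\rm(Regularity)} $\nabla\cdot\sigma_n=0$, and $(\sigma_n)_n\in C^\g(\T^3;\ell^2)$ for some $\g\in(0,1)$.
\item\label{it:nondeg} {\rm(Non-degeneracy)} There is $k_0\in\N$ such that every smooth $\sigma\in H$ can be written as $\sigma=\sum_nh_n\sigma_n$ with $\|h\|_{\ell^2}\lesssim\|\sigma\|_{k_0}$.
\end{enumerate}
\end{assumption}

The noise \eqref{eq:Kraichnan} satisfies this for all $\g<\g_0\wedge1$ and $k_0\geq\frac32+\g_0$. Fix $s=\frac12\min\{\g,\frac18\}$ and set
$$
B_\sigma v=\p[(\sigma\cdot\nabla)v],\qquad B_n=B_{\sigma_n},\qquad L=\Delta+\tfrac12\textstyle\sum_nB_n^2,
$$
where transport terms are read in divergence form when necessary. Then $L:\Hs^1\to\Hs^{-1}$ is bounded, each $B_n$ is skew-symmetric, and
\begin{equation}
\label{eq:B}
\textstyle\sum_n\|B_nv\|_r^2\lesssim\|v\|_{r+1}^2\ \ (r\in\{-1,0,s\}),\qquad 2\lb Lv,v\rb+\sum_n\|B_nv\|^2=-2\|v\|_1^2 .
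\end{equation}
For $\eps\in(0,1]$, let $S_\eps$ be the convolution with a standard non-negative mollifier, and let $S_0$ be the identity. Put $b(v,w)=\p[(S_\eps v\cdot\nabla)w]$ and $F(v)=b(v,v)$. Then
\begin{equation}
\label{eq:b}
\lb b(v,w),w\rb=0,\qquad \|b(v,w)\|_{-1}\leq\|v\|_{L^4}\|w\|_{L^4}.
\end{equation}
Leray's regularization is
\begin{equation}
\label{eq:reg}
\dd u=[Lu-F(u)+f]\,\dd t+\textstyle\sum_nB_nu\,\dd W^n,\qquad u_0=x\in H.
\end{equation}
For $\eps=0$ this is the It\^o form of \eqref{eq:NS}. For $\eps>0$, the variational theory \cite[Chapters 4 and 5]{LR15} gives a unique global solution with paths in $C([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);\Hs^1)$. It is a measurable function $u=\Phi_x(W)$ of the noise, and a Markov process whose transition probabilities we denote by $P^\eps_t(x)=P_t^\eps(x,\cdot)$. Almost surely $\frac{\dd}{\dd t}\|u\|^2+2\|u\|_1^2=2\lb f,u\rb$, and so
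\begin{equation}
\label{eq:energy}
\|u_t\|\leq e^{-t}\|x\|+(1-e^{-t})\|f\|,\qquad \int_t^{t'}\|u\|_1^2\,\dd r\leq\|u_t\|^2+(t'-t)\|f\|^2.
\end{equation}
For deterministic $h\in L^2(0,T;\ell^2)$, set $\sigma_h=\sum_nh_n\sigma_n$. By Girsanov's theorem, $\Phi_x(W+\int_0^\cdot h)$ solves \eqref{eq:reg} with the additional drift $B_{\sigma_h}u$. It also satisfies \eqref{eq:energy}.

\begin{definition}[Leray solutions]
\label{def:Leray}
A \emph{Leray solution} of \eqref{eq:NS} is a martingale solution $u$ of \eqref{eq:reg} with $\eps=0$, with paths in $C_{\rm w}([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);\Hs^1)$, having the following property. For some sequence $\eps_j\downarrow0$, the solutions $u^{\eps_j}$ of \eqref{eq:reg} with the same initial law converge to $u$ in law on $C([0,\infty);\Hs^{-1})$.
\end{definition}

For any initial law on $H$, every sequence $\eps_j\downarrow0$ has a subsequence that produces a Leray solution. This is the usual compactness argument, see \cite{FG95} and \cite[Subsection 5.4]{A26}.

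\subsection{Energy estimates and stochastic maximal $L^p$-regularity}

\begin{lemma}[Energy estimates]
\label{l:energy}
Let $I=[t,t']$ have length at most one. Let $(a_r)_r$ be progressively measurable linear operators with $\|a_rz\|_{-1}\leq K\|z\|_{L^4}$, and let $z$ be a variational solution of
$$
\dd z=[Lz-az+g]\,\dd r+\textstyle\sum_n[B_nz+G_n]\,\dd W^n\quad\text{on }I.
$$
Then
$$
\E\|z\|^2_{\En(I)}\lesssim_K\E\|z_t\|^2+\E\int_I\Big(\|g\|_{-1}^2+\sum_n\|G_n\|^2\Big)\,\dd r .
$$
If $G=0$, this holds almost surely without expectations. If also $g=0$, then $\frac{\dd}{\dd r}\|z\|^2+\|z\|_1^2\leq C_K\|z\|^2$. The endpoint $t'$ may be a stopping time.
\end{lemma}

\begin{proof}
By It\^o's formula and \eqref{eq:B},
\begin{multline*}
\dd\|z\|^2+2\|z\|_1^2\,\dd r=\Big[2\lb g-az,z\rb+\sum_n\big(2\lb B_nz,G_n\rb+\|G_n\|^2\big)\Big]\dd r\\
+2\sum_n\lb G_n,z\rb\,\dd W^n.
\end{multline*}
Since $|\lb az,z\rb|\lesssim K\|z\|^{1/4}\|z\|_1^{7/4}$, the claims follow from the inequalities of Young, Gr\"onwall and Burkholder-Davis-Gundy. If $G=0$, there is no martingale term.
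\end{proof}

Let $u,v$ solve \eqref{eq:reg} with the same noise and with data $x,y$. For $w=v-u$ we have $\lb F(v)-F(u),w\rb=\lb b(w,u),w\rb$. The same computation therefore gives, for $T\leq1$,
\begin{equation}
\label{eq:stability}
\|v-u\|_{\En(0,T)}\lesssim_K\|x-y\|\quad\text{a.s.\ on }\ \{\textstyle\sup_{[0,T]}\|u\|_{L^4}\leq K\}.
\end{equation}
This is uniform in $\eps$. It holds for $\eps=0$ as long as both solutions are bounded in $L^4$, since It\^o's formula then applies. For fixed $\eps>0$, the bound $\|S_\eps w\|_{L^\infty}\lesssim_\eps\|w\|$ gives moreover
\begin{equation}
\label{eq:Lip}
\textstyle\sup_{[0,t]}\|v-u\|\lesssim_{\eps,t,\|x\|}\|x-y\|\quad\text{a.s.}
\end{equation}

We need one result beyond energy estimates, the stochastic maximal regularity of the Stokes system with transport noise. See \cite[Theorem 3.2]{AV24}, and Step 1 of the proof of \cite[Theorem 5.5]{A26}. For $p=8/3$, $x\in X$ and a stopping time $\tau\leq1$, the solution of $\dd z=[Lz+g]\,\dd t+\sum_nB_nz\,\dd W^n$, $z_0=x$, is continuous in $X$ and satisfies
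\begin{equation}
\label{eq:SMR}
\E\sup_{[0,\tau]}\|z\|_X^p+\E\int_0^\tau\|z\|^p_{\Hs^{1,4}}\,\dd t\lesssim\|x\|_X^p+\E\int_0^\tau\|g\|_{\Hs^{-1,4}}^p\,\dd t,
\end{equation}
whenever the right-hand side is finite. For $K>0$, set
$$
\U_K=\{z\in X:\ \|z\|_Y<K,\ \|z\|>1/K\}.
$$

\begin{lemma}[Short-time bounds]
\label{l:short}
Let $\eps,T\in(0,1]$ and $x\in X$. The solution of \eqref{eq:reg} is continuous in $X$. If $\|x\|_Y\leq K/2$ and $\tau_K=\inf\{t:\|u_t\|_Y\geq K\}$, then, uniformly in $\eps$,
$$
\E\sup_{[0,T\wedge\tau_K]}\|u\|_X\lesssim_K1+\|x\|_X,\qquad \E\sup_{[0,T\wedge\tau_K]}\|u-x\|_Y\lesssim_K(1+\|x\|_X)T^{1/40}.
$$
In particular $\P(\tau_K\leq T)\lesssim_K(1+\|x\|_X)T^{1/40}$. If $x\in\U_{K/2}$, the same bound holds for the probability of leaving $\U_K$ by time $T$.
\end{lemma}

\begin{proof}
For fixed $\eps$, the field $S_\eps u$ is bounded by a deterministic constant. Hence $u$ solves a linear equation in which $b(u,\cdot):L^4\to\Hs^{-1,4}$ is a bounded lower-order term. By a fixed point argument and uniqueness, $u$ has the regularity in \eqref{eq:SMR}. Next, uniformly in $\eps$,
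$$
\|F(u)\|_{\Hs^{-1,4}}\lesssim\|u\|_{L^4}\|u\|_{L^\infty}\lesssim\|u\|_{L^4}^{5/4}\|u\|_{\Hs^{1,4}}^{3/4}.
$$
The first bound follows from \eqref{eq:SMR} with $\tau=T\wedge\tau_K$ and Young's inequality. The equation, \eqref{eq:B}, \eqref{eq:b} and \eqref{eq:energy} give $\E\sup_{[0,T\wedge\tau_K]}\|u-x\|_{-1}\lesssim_KT^{1/2}$. The second bound follows from $\|z\|_Y\lesssim\|z\|_{-1}^{1/20}\|z\|_X^{19/20}$. Each of the two exits forces $\|u-x\|_Y\gtrsim_K1$, which gives the last claims.
\end{proof}

\subsection{Projected transport operators}
For smooth $\sigma^1,\sigma^2,\ldots\in H$, define
$$
B[\sigma^1]=B_{\sigma^1},\qquad B[\sigma^1,\dots,\sigma^{d+1}]=\big[B[\sigma^1,\dots,\sigma^d],B_{\sigma^{d+1}}\big].
$$
Let $|A|$ be the largest of the norms of $A:\Hs^{r+1}\to\Hs^r$ for $r\in\{-1,0,s\}$. There is $k_1\in\N$ such that
\begin{equation}
\label{eq:orderone}
|B[\sigma^1,\dots,\sigma^d]|\lesssim\textstyle\prod_i\|\sigma^i\|_{C^{k_1}}\qquad\text{for } d\leq6.
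\end{equation}
Indeed, $\p B_\sigma\p$ is a pseudodifferential operator of order one, whose principal symbol is a scalar multiple of that of $\p$. This symbol commutes with the principal symbol of any operator $A=\p A\p$ of order one, so the commutator has order one as well. Now \eqref{eq:orderone} follows by induction from the continuity of the symbolic calculus \cite{Taylor}.

We denote by $\mathsf e_1,\mathsf e_2,\mathsf e_3$ the coordinate vectors, and set $\mathsf E_j=\mathsf e_j\otimes\mathsf e_j$.

\begin{lemma}[Infinite rank]
\label{l:rank}
Let $z\in H$. If all $B_\sigma z$, with $\sigma\in H$ smooth, lie in one finite-dimensional subspace of $H$, then $z=0$.
\end{lemma}

\begin{proof}
After complexification, take $\sigma=e^{2\pi\im Nx_l}\mathsf e_i$ with $l\neq i$. As $N\to\infty$, $B_\sigma z\to0$ in distributions, and hence in $L^2$ by the hypothesis. Its Fourier coefficient at $\xi+N\mathsf e_l$ tends to $2\pi\im\xi_i(I-\mathsf E_l)\widehat z(\xi)$. Thus $\partial_iz^j=0$ whenever $l\notin\{i,j\}$. Such an $l$ exists for all $i,j$.
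\end{proof}

\section{Singular times, strong Feller property and mixing}
\label{s:main}

\subsection{Statement of the main results}
We recall \cite[Definition 5.4]{A26}.

\begin{definition}[Regular and singular times]
A time $t_0>0$ is \emph{regular} for $u$ if, for each $\alpha\in(0,1)$, there are $t<t_0$ and a stopping time $\tau\geq t$ such that $\P(\tau>t_0)>1-\alpha$ and $u\in C_{\rm loc}^{1/2-,(1+\g)-}((t,\tau)\times\T^3)$ a.s. The set of all other times in $[0,\infty)$ is denoted by $\si$.
\end{definition}

The space above consists of the functions that are locally H\"older continuous of every order below $1/2$ in time and below $1+\g$ in space.

\begin{theorem}[Absence of singular times]
\label{t:singular}
For every Leray solution of \eqref{eq:NS}, with any initial law on $H$, it holds that $\si=\{0\}$. Moreover, $u_t\in X$ a.s.\ for every $t>0$.
\end{theorem}

\begin{theorem}[Markov and strong Feller properties]
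\label{t:Feller}
For every Leray solution $u$, there is a Markov transition semigroup $(P_t)_t$ on $X$ with the following properties.
\begin{enumerate}[{\rm(1)}]
\item For all $r,t>0$, the law of $u_{r+t}$ given $(u_{r'})_{r'\leq r}$ is $P_t(u_r)$. For each $x\in X$, the measures $P_t(x)$ are the marginals of a Leray solution started at $x$.
\item The estimate \eqref{eq:TV} below holds for $P_t$, with $y\in X$.
\item If $f\neq0$, then for all $t>0$ and all bounded Borel $\psi$, the function $P_t\psi$ is continuous on $X$ for the topology of $H$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Exponential mixing]
\label{t:mixing}
If $f\neq0$, then $(P_t)_t$ has a unique invariant probability measure $\pi$. There are $C,c>0$, depending only on $f$ and the noise, such that
$$
\tv(P_t(x),\pi)\leq C(1+\|x\|)e^{-ct}\qquad\text{for all }x\in X,\ t\geq0.
$$
\end{theorem}

All three are consequences of the next estimate, whose proof occupies Sections \ref{s:coupling}--\ref{s:pressure}.

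\begin{theorem}[Uniform continuity in total variation]
\label{t:TV}
There is $\theta>0$, depending only on $\g$ and $k_0$, with the following property. For each $M\geq1$ there is $C_M$ such that
\begin{equation}
\label{eq:TV}
\tv\big(P^\eps_t(x),P^\eps_{t+r}(y)\big)\leq\frac{C_M}{t\wedge1}\big(\|x-y\|+r\big)^\theta
\end{equation}
for all $\eps\in(0,1]$, $t>0$, $r\geq0$, $y\in H$, and all $x\in X$ with $\|x\|_X\leq M$ and $\|x\|\geq1/M$.
\end{theorem}

In the rest of this section we take Theorem \ref{t:TV} for granted.

\subsection{Absence of singular times -- Proof of Theorem \ref{t:singular}}
Let $X_M$ be the closed ball of radius $M$ in $X$.

\begin{lemma}[Tightness at every time]
\label{l:tight}
For all $R,t_0,\alpha>0$ there is $M$ such that $P^\eps_t(x,H\setminus X_M)\leq\alpha$ for all $\eps\in(0,1]$, $t\geq t_0$ and $\|x\|\leq R$.
\end{lemma}

\begin{proof}
Let $\mu>0$ satisfy $2\mu^2<t_0\wedge1$. By \eqref{eq:energy}, there is a deterministic $t'\in(\mu^2,2\mu^2)$ with $\E\|u_{t-t'}\|_1^2\lesssim_R\mu^{-2}$. Hence $\|u_{t-t'}\|_1\leq M_1=M_1(R,\mu,\alpha)$ with probability at least $1-\alpha/2$. By the Markov property, it suffices to show that $P^\eps_{t'}(z,H\setminus X_M)\leq\alpha/2$ whenever $\|z\|_1\leq M_1$.

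Suppose first that $\|z\|\leq\mu$, and let $v$ start at $z$. By \eqref{eq:energy}, $\E\|v_r\|_1^2\leq1+\|f\|^2$ for some $r\in(0,\mu^2)$. So $v_r\in X_{M_2}$ with probability at least $1-\alpha/4$, where $M_2$ does not depend on $\mu$. Lemma \ref{l:short}, applied from time $r$, gives
$$
P^\eps_{t'}(z,H\setminus X_M)\leq\alpha/4+C_{M_2}(\mu^{1/20}+M^{-1}).
$$
We fix $\mu$ so small that this is at most $\alpha/2$ for all large $M$.

Suppose now that $\|z\|>\mu$. For $\delta\in(0,1)$, Theorem \ref{t:TV} and \eqref{eq:energy} give
$$
P^\eps_{t'}(z,H\setminus X_M)\leq\frac1\delta\int_0^\delta P^\eps_{t'+r}(z,H\setminus X_M)\,\dd r+C\delta^\theta\leq C\big(\delta^{-1}M^{-2}+\delta^\theta\big),
$$
with $C=C(\mu,M_1)$. Choose $\delta$ small, and then $M$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:singular}]
Fix $t_0,\alpha>0$. By Lemmas \ref{l:tight} and \ref{l:short}, there are $M$, $K$ and $\delta\in(0,t_0/2)$ such that the approximations of $u$ satisfy
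$$
\inf_{t\geq t_0/2}\P(u^\eps_t\in X_M)\geq1-\alpha,\qquad \P\Big(\sup_{|t-t_0|\leq\delta}\|u^\eps_t\|_{L^4}\leq K\Big)\geq1-2\alpha .
$$
These events are closed in $C([0,\infty);\Hs^{-1})$, so the bounds hold for $u$ too. In particular $u_t\in X$ a.s.\ for all $t>0$.

Take $t\in(t_0-\delta,t_0)$, and let $(v,\tau_v)$ be the maximal strong solution of \eqref{eq:NS} with $v_t=u_t$. By \cite[Theorems 2.4 and 2.7]{AV24}, $v$ belongs to $C_{\rm loc}^{1/2-,(1+\g)-}((t,\tau_v)\times\T^3)$. It is continuous in $X$ on $[t,\tau_v)$, and \cite[Proposition 4.1]{A26}, in the setting $(\Hs^{-1,4},\Hs^{1,4},\frac83,0)$, gives
$$
\P(\tau_v\leq t_0)\leq C_{M,t_0}(t_0-t)^{2/3}+\P(u_t\notin X_M).
$$
Let $\tau=\tau_v\wedge\inf\{r\geq t:\|u_r\|_{L^4}>K\}$. By \eqref{eq:stability} with $\eps=0$, we have $u=v$ on $[t,\tau)$. If $t$ is close enough to $t_0$, then $\P(\tau>t_0)>1-4\alpha$. Hence $t_0$ is regular.
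\end{proof}

\begin{remark}[The blow-up time has no atoms]
Let $f=0$, and let $\tau_v$ be the lifetime of the strong solution with datum in $\Hs^1$. Before $\tau_v$, this solution agrees with a Leray solution \cite[Propositions 5.3 and 5.9]{A26}. Theorem \ref{t:singular} and the Serrin criterion \cite[Theorem 2.9]{AV24} then give $\P(\tau_v=t_0)=0$ for every $t_0\in(0,\infty)$. This statement does not refer to any choice of weak solution.
\end{remark}

\subsection{The Markov semigroup -- Proof of Theorem \ref{t:Feller}}

\begin{lemma}[Continuity at the state of rest]
\label{l:zero}
If $f\neq0$ and $t>0$, then $\sup_\eps\tv(P^\eps_t(0),P^\eps_t(y))\to0$ as $\|y\|\to0$.
\end{lemma}

\begin{proof}
Let $u$ start at $0$, and let $0<r<(t\wedge1)/2$. The energy balance gives $\sup_{[0,r]}\|u\|\leq r\|f\|$ and $\int_0^r\|u\|_1^2\leq r^2\|f\|^2$. Testing \eqref{eq:reg} with $f$, we obtain $\E|\lb u_r,f\rb-r\|f\|^2|\lesssim r^{3/2}$. Together with Lemma \ref{l:short}, this shows that the event
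$$
\{\tau_1>r,\ u_r\in X_M,\ \|u_r\|\geq r\|f\|/2\}
$$
has probability at least $1-C(r^{1/40}+M^{-1})$. On this event, \eqref{eq:stability} shows that the solution started at $y$ lies within $C\|y\|$ of $u$ at time $r$. By the Markov property and Theorem \ref{t:TV},
$$
\tv(P^\eps_t(0),P^\eps_t(y))\leq C(r^{1/40}+M^{-1})+C_{r,M,t}\|y\|^\theta .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Feller}]
We follow the compactness method of \cite{DPD03,DO06}. Let $\psi$ be bounded and Lipschitz on $\Hs^{-1}$, and let $t>0$. The functions $P^\eps_t\psi$ are equicontinuous for the topology of $H$ at each point of $X$. Away from $0$ this is Theorem \ref{t:TV}. At $0$ it follows from Lemma \ref{l:zero} if $f\neq0$, and from \eqref{eq:energy} if $f=0$.

Pass to a subsequence of the sequence defining $u$, along which the solutions started at the points of a countable dense subset of $X$ converge in law. By equicontinuity, $P^{\eps_j}_t(x)$ converges weakly on $\Hs^{-1}$ for all $x\in X$ and $t>0$. Call the limit $P_t(x)$. These are the marginals of a Leray solution started at $x$, and they are carried by $X$. On each compact set $X_M$, the topologies of $H$ and $\Hs^{-1}$ agree, $P_t\psi$ is continuous, and $P^{\eps_j}_t\psi\to P_t\psi$ uniformly.

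Let $r>0$, and let $\Psi$ be bounded and continuous on $C([0,r];\Hs^{-1})$. Then
$$
\E[\Psi(u^{\eps_j})\psi(u^{\eps_j}_{r+t})]=\E[\Psi(u^{\eps_j})P^{\eps_j}_t\psi(u^{\eps_j}_r)].
$$
By Lemma \ref{l:tight}, $\sup_j\P(u^{\eps_j}_r\notin X_M)\to0$ as $M\to\infty$. We may therefore pass to the limit, using a bounded continuous extension of $P_t\psi|_{X_M}$. This proves (1). The same argument for solutions started at $x\in X$ gives the semigroup property. Finally, $\tv$ is lower semicontinuous under weak convergence, so (2) and (3) follow from Theorem \ref{t:TV} and Lemma \ref{l:zero}.
\end{proof}

\subsection{Exponential mixing -- Proof of Theorem \ref{t:mixing}}
We first show that neighbourhoods of the state of rest are accessible. The mechanism is enhanced dissipation, as in \cite{CKRZ}.

\begin{lemma}[Accessibility]
\label{l:access}
For $R\geq\|f\|$ and $\mu\in(0,1)$, there is $c_0>0$ such that
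$$
P^\eps_\mu\big(x,\{z:\|z\|\leq(2+\|f\|)\mu\}\big)\geq c_0\qquad\text{for all }\eps\in(0,1],\ \|x\|\leq R.
$$
\end{lemma}

\begin{proof}
For smooth $\sigma\in H$, the operator $B_\sigma$ generates an orthogonal group on $H$, which acts continuously on each $\Hs^k$. Let $\mathcal G$ be the group generated by all $e^{B_\sigma}$.

\smallskip
\emph{Step 1: For each $N$, there is $U\in\mathcal G$ with $\|\Pi_NU\Pi_N\|\leq1/N$.}
This is a classical weak mixing argument, cf.\ \cite{BR88}. If the claim fails, then $\lb U\Pi_NU^{-1},\Pi_N\rb_{\rm HS}=\|\Pi_NU\Pi_N\|^2_{\rm HS}\geq N^{-2}$ for all $U$. The element of least Hilbert-Schmidt norm in the closed convex hull of $\{U\Pi_NU^{-1}:U\in\mathcal G\}$ is then non-zero, compact and self-adjoint, and it commutes with $\mathcal G$. One of its eigenspaces is a non-trivial, finite-dimensional, $\mathcal G$-invariant subspace. Differentiating $e^{tB_\sigma}$ on this subspace contradicts Lemma \ref{l:rank}.

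\smallskip
\emph{Step 2: Conclusion.}
Write $U=e^{B_{\sigma^m}}\cdots e^{B_{\sigma^1}}$, and let $\delta<\mu/2$. Choose a deterministic $\delta$-periodic control $h$ as follows. On the first half of each period, $h=0$. On the $i$-th of $m$ equal parts of the second half, $\sigma_h=(2m/\delta)\sigma^i$. Let $v=\Phi_x(W+\int_0^\cdot h)$.

Let $t$ lie in the first half of a period. Then the equation $\dot\zeta=B_{\sigma_h}\zeta$ has propagator $U$ from $t$ to $t+\delta$. Its solution with $\zeta_{t+\delta}=e_n$ is bounded in $\Hs^3$ on $[t,t+\delta]$, uniformly in $\delta$. The control cancels in $\dd\lb v,\zeta\rb$, so \eqref{eq:energy} gives $\E\|\Pi_N(v_{t+\delta}-Uv_t)\|\leq C_{N,U,R}\,\delta^{1/2}$. Therefore
$$
\E\|v_{t+\delta}\|\leq N^{-1}\big(R+\E\|v_t\|_1+\E\|v_{t+\delta}\|_1\big)+C_{N,U,R}\,\delta^{1/2}.
$$
The admissible $t\in(0,\mu-\delta)$ form a set of measure at least $\mu/4$. Average over it, use \eqref{eq:energy}, and choose $N$ large and then $\delta$ small. We obtain $\E\|v_{t+\delta}\|\leq\mu$ for some such $t$. By \eqref{eq:energy}, $\|v_\mu\|\leq(2+\|f\|)\mu$ with probability at least $1/2$. The control does not depend on $x$ or $\eps$. The Cameron-Martin formula and the Cauchy-Schwarz inequality give the claim with $c_0=\frac14\exp(-\|h\|^2_{L^2(0,\mu;\ell^2)})$.
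\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mixing}]
By \eqref{eq:energy}, the ball of radius $R=1+\|f\|$ in $H$ is invariant, and is entered by time $\log(1+\|x\|)$. By Lemma \ref{l:zero}, we can choose $\mu$ such that $\tv(P^\eps_1(0),P^\eps_1(z))\leq1/4$ for $\|z\|\leq(2+\|f\|)\mu$. Lemma \ref{l:access} then gives
$$
\tv(P^\eps_{1+\mu}(x),P^\eps_{1+\mu}(y))\leq1-c_0/2\qquad\text{for }\|x\|,\|y\|\leq R.
$$
Iterating, we get $\tv(P^\eps_t(x),P^\eps_{t+r}(0))\leq C(1+\|x\|)e^{-ct}$ for all $t,r\geq0$, uniformly in $\eps$. This bound passes to $P_t$. Hence $P_t(0)$ converges in total variation to an invariant measure $\pi$, and the stated estimate holds. The estimate implies uniqueness.
\end{proof}

\section{From controllability to coupling -- Proof of Theorem \ref{t:TV}}
\label{s:coupling}
Fix $K\geq1$ and write $\U=\U_K$. In this section and the next, constants may depend on $K$, $f$ and the noise, and exponents depend only on $\g$ and $k_0$. Neither depends on $\eps\in(0,1]$, $x\in\U$ or $T\in(0,1)$.

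\subsection{The linearized equation}
Let $u$ solve \eqref{eq:reg} with $x\in\U$. Let $\tau$ be its exit time from $\U$, and put $\ex_T(x)=\P(\tau\leq T)$. Consider
\begin{equation}
\label{eq:lin}
\dd y=[Ly-a_ry]\,\dd r+\textstyle\sum_nB_ny\,\dd W^n,\qquad a_ry=\one_{\{r<\tau\}}\big(b(u_r,y)+b(y,u_r)\big).
\end{equation}
Apply the pathwise bound of Lemma \ref{l:energy} to a countable dense set of data. It shows that the solution map from time $t$ to time $r\leq1$ is a random bounded operator $J_{t,r}$ on $H$, with $\|J_{t,r}\|\lesssim1$. By approximation with simple random variables, it also gives the solution for $\F_t$-measurable data. We use jointly measurable versions. The cocycle identity holds almost surely for fixed times, and Duhamel's formula holds for adapted forcings in $L^2((0,T)\times\Omega;H)$. Set
$$
J=J_{0,T},\qquad \A h=\sum_n\int_0^Th_n(t)J_{t,T}B_nu_t\,\dd t\quad\text{for }h\in L^2(0,T;\ell^2).
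$$

\begin{proposition}[Controllability at polynomial cost]
\label{p:control}
There are $m\geq1$ and $C>0$, and an event of probability at most $CT$, outside of which the following holds on $\{\tau>T\}$. For every $\rho\in H$, there is $h\in L^2(0,T;\ell^2)$ with
$$
\|h\|\leq CT^{-m}\|\rho\|\qquad\text{and}\qquad\|J\rho+\A h\|\leq T\|\rho\|.
$$
\end{proposition}

The proof is postponed to Section \ref{s:control}. We first deduce Theorem \ref{t:TV}.

\subsection{One step of the coupling}
Set $\kappa=1/(12(m+1))$.

\begin{lemma}[Superlinear contraction]
\label{l:step}
There is $R_*>0$ with the following property. Let $R\leq R_*$, $T=R^\kappa$, and $x,y\in\U$ with $\|x-y\|\leq R$. Then the solutions $u,v$ of \eqref{eq:reg} started at $x,y$ can be coupled so that
$$
\P\big(u,v\text{ stay in }\U\text{ on }[0,T],\ \|u_T-v_T\|>R^{1+\kappa/2}\big)\leq\ex_T(x)+CT.
$$
\end{lemma}

\begin{proof}
Put $\eta=R^{1/2}$. The choice of $\kappa$ gives $T^{-m}\eta^{1/6}=T$. Let $W',W''$ be independent copies of the noise, and set
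$$
W=\sqrt{1-\eta^2}\,W'+\eta W''.
$$
Let $u,\tau,a,J,\A$ be built from $x$ and $W$, and let $u',\tau',a',J',\A'$ be built from $x$ and $W'$. Put $\rho=y-x$.

\smallskip
\emph{Step 1: It holds that}
\begin{equation}
\label{eq:compare}
\E\Big[\one_{\{\tau\wedge\tau'>T\}}\big(R^{-2}\|(J-J')\rho\|^2+\|\A-\A'\|^2\big)\Big]\lesssim\eta^{2/3}.
\end{equation}
We work up to the time $\tau\wedge\tau'\wedge T$. Write $W'=\sqrt{1-\eta^2}\,W+\eta W^\perp$, with $W^\perp$ independent of $W$. Suppose that $z$ and $z'$ have stochastic parts $\sum_nB_nz\,\dd W^n$ and $\sum_nB_nz'\,\dd W'^n$. Then $z-z'$ fits Lemma \ref{l:energy} for the noise $(W,W^\perp)$, with zero vector fields attached to $W^\perp$, and with $\sum_n\|G_n\|^2\lesssim\eta^2\|z'\|_1^2$.

Applied to $u$ and $u'$, this gives $\E\|u-u'\|_\En^2\lesssim\eta^2$. Both are bounded in $L^4$, so \eqref{eq:Lady} gives $\|u-u'\|_{L^8L^4}\lesssim\|u-u'\|_\En^{1/3}$. Next let $z,z'$ solve the two linearized equations from time $t$. Their difference has the additional forcing $(a'-a)z'$, and
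$$
\|(a'-a)z'\|_{L^2\Hs^{-1}}\lesssim\|u-u'\|_{L^8L^4}\|z'\|_{L^{8/3}L^4}\lesssim\|u-u'\|_\En^{1/3}\|z'_t\|.
$$
Hence
$$
\E\big[\one_{\{\tau\wedge\tau'>T\}}\|z_T-z'_T\|^2\big]\lesssim\E\Big[\one_{\{\tau\wedge\tau'>t\}}\Big(\|z_t-z_t'\|^2+\big(\eta^2+\|u-u'\|_\En^{2/3}\big)\|z_t'\|^2\Big)\Big].
$$
The choice $t=0$, $z_0=z_0'=\rho$ bounds the first term in \eqref{eq:compare}. For the second, take $z_t=B_nu_t$ and $z_t'=B_nu_t'$, sum over $n$ and integrate over $t$. By \eqref{eq:B} and \eqref{eq:energy}, this gives the required bound for the Hilbert-Schmidt norm of $\A-\A'$.

\smallskip
\emph{Step 2: Choice of the shift.}
Fix a dense sequence in the ball of radius $CT^{-m}R$ of $L^2(0,T;\ell^2)$. Let $h$ be its first element with $\|J'\rho+\A'h\|\leq2TR$, and let $h=0$ if there is none. Then $h$ is a countably-valued function of $W'$. By Proposition \ref{p:control}, \eqref{eq:compare} and Chebyshev's inequality,
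\begin{equation}
\label{eq:residual}
\|J\rho+\A h\|\leq2TR+\eta^{1/6}(R+\|h\|)\lesssim TR
\end{equation}
on $\{\tau>T\}$, outside an event of probability at most $\P(\tau'\leq T)+CT+C\eta^{1/3}\leq\ex_T(x)+CT$.

Define $v=\Phi_y(W+\int_0^\cdot h)$. Conditionally on $W'$, we have shifted $W''$ by the deterministic path $\eta^{-1}\int_0^\cdot h$. By the Cameron-Martin formula and Pinsker's inequality, the law of $W+\int_0^\cdot h$ is within $CT^{-m}R/\eta\lesssim T$ of the law of $W$ in total variation. On an extension of the probability space, we can thus change $v$ on an event of probability at most $CT$ so that it has the correct law. It remains to estimate the unchanged process.

\smallskip
\emph{Step 3: The nonlinear error.}
The following bounds hold almost surely for each deterministic $h$. They therefore hold for our countably-valued $h$, although it is not adapted. Before $\tau$, the difference $w=v-u$ solves \eqref{eq:lin} with $w_0=\rho$ and the forcing
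$$
B_{\sigma_h}u+g,\qquad g=B_{\sigma_h}w-b(w,w).
$$
We work on the event that $u$ and $v$ stay in $\U$ on $[0,T]$. Since $\lb g,w\rb=0$, the proof of Lemma \ref{l:energy} gives $\|w\|_\En\lesssim R+\|h\|\lesssim T^{-m}R$. Since $\|w\|_{L^4}\lesssim1$, \eqref{eq:b} and \eqref{eq:Lady} give
$$
\|g\|_{L^2\Hs^{-1}}\lesssim\|h\|\|w\|_\En+\|w\|_\En^{4/3}\lesssim(T^{-m}R)^{4/3}\leq TR.
$$
The solution of \eqref{eq:lin} with datum $\rho$ and forcing $B_{\sigma_h}u$ equals $J\rho+\A h$ at time $T$. By the pathwise part of Lemma \ref{l:energy}, $\|w_T-J\rho-\A h\|\lesssim TR$. Together with \eqref{eq:residual}, this gives $\|w_T\|\leq CR^{1+\kappa}\leq R^{1+\kappa/2}$ if $R_*$ is small.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem \ref{t:TV}]
\emph{Step 1: If $R$ is small, $x,y\in\U_{K/2}$, $\|x-y\|\leq R$ and $t\geq2R^\kappa$, then}
\begin{equation}
\label{eq:TVX}
\tv(P^\eps_t(x),P^\eps_t(y))\lesssim(1+\|x\|_X+\|y\|_X)R^{\kappa/40}.
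\end{equation}
Set $R_0=R$, $R_{j+1}=R_j^{1+\kappa/2}$, $T_j=R_j^\kappa$ and $\Sigma_j=\sum_{i\geq j}T_i$. For small $R$ we have $\Sigma_0\leq2R^\kappa$. Put $t_j=t-\sum_{i<j}T_i$, and let $\psi:H\to[0,1]$ be Lipschitz. Let $D_j$ be the least non-negative number such that
$$
|P^\eps_{t_j}\psi(z)-P^\eps_{t_j}\psi(z')|\leq2\ex_{\Sigma_j}(z)+2\ex_{\Sigma_j}(z')+D_j
$$
for all $z,z'\in\U$ with $\|z-z'\|\leq R_j$. Use the coupling of Lemma \ref{l:step} on $[0,T_j]$, and denote the two exit times by $\tau_u,\tau_v$. The left-hand side above is then at most
\begin{multline*}
2\ex_{T_j}(z)+\ex_{T_j}(z')+CT_j+D_{j+1}\\
+2\,\E\big[\one_{\{\tau_u>T_j\}}\ex_{\Sigma_{j+1}}(u_{T_j})+\one_{\{\tau_v>T_j\}}\ex_{\Sigma_{j+1}}(v_{T_j})\big].
\end{multline*}
By the Markov property, $\ex_{\Sigma_j}(z)=\ex_{T_j}(z)+\E[\one_{\{\tau_u>T_j\}}\ex_{\Sigma_{j+1}}(u_{T_j})]$, and likewise for $z'$. Hence $D_j\leq D_{j+1}+CT_j$. By \eqref{eq:Lip}, $D_j\to0$ for fixed $\eps$, $t$ and $\psi$. So $D_0\leq C\Sigma_0$, with $C$ independent of all three. Taking the supremum over $\psi$ and using Lemma \ref{l:short}, we obtain \eqref{eq:TVX}.

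\smallskip
\emph{Step 2: The case $r=0$.}
Let $x$ be as in the theorem, and choose $K=K(M)$ with $x\in\U_{K/8}$. Let $y\in H$. We may assume that $R=\|x-y\|$ is small and positive. Run $u,v$ from $x,y$ with the same noise, and let $\Omega_0$ be the event that $u$ stays in $\U_{K/4}$ on $[0,R]$. By Lemma \ref{l:short},
$$
\P(\Omega\setminus\Omega_0)\lesssim R^{1/40},\qquad \E\big[\one_{\Omega_0}\textstyle\sup_{[0,R]}\|u\|_X\big]\lesssim1.
$$
By \eqref{eq:stability}, $\|v-u\|_{\En(0,R)}\lesssim R$ on $\Omega_0$. So there is a deterministic $t'\in(0,R)$ with $\E[\one_{\Omega_0}\|v_{t'}-u_{t'}\|_1^2]\lesssim R$. Outside a further event of probability at most $CR^{1/2}$, we have $\|v_{t'}-u_{t'}\|_1\leq R^{1/4}$. There, $u_{t'},v_{t'}\in\U_{K/2}$ and $\|v_{t'}\|_X\leq\|u_{t'}\|_X+1$. The Markov property and \eqref{eq:TVX} give $\tv(P^\eps_t(x),P^\eps_t(y))\lesssim R^{\kappa/40}$ for $t\geq CR^\kappa$. For smaller $t$ we have $R^{\kappa/40}/t\gtrsim1$. This proves \eqref{eq:TV} for $r=0$, with exponent $\kappa/40$.

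\smallskip
\emph{Step 3: Continuity in time.}
By Lemma \ref{l:short} and \eqref{eq:energy}, $\E\|u_r-x\|\lesssim r^{1/40}$. Hence Step 2 gives
$$
\tv(P^\eps_t(x),P^\eps_{t+r}(x))\leq\E\,\tv(P^\eps_t(x),P^\eps_t(u_r))\lesssim(t\wedge1)^{-1}r^{\kappa/1600}.
$$
The triangle inequality concludes the proof, with $\theta=\kappa/1600$.
\end{proof}

\section{Quantifying hypoellipticity -- Proof of Proposition \ref{p:control}}
\label{s:control}
The key ingredient is the following deterministic estimate, which is proved in Section \ref{s:pressure}. For $v,\varphi\in\Hs^1$ and $k\in\N$, set
$$
o_k(v,\varphi)=\sup\big\{|\lb B[\sigma^1,\dots,\sigma^d]v,\varphi\rb|:\ d\leq6,\ \sigma^i\in H\text{ smooth},\ \|\sigma^i\|_{C^k}\leq1\big\}.
$$

\begin{proposition}[Quantitative H\"ormander condition on spheres]
\label{p:algebra}
For each $k\in\N$ there is $m>0$ such that, for all $\alpha\in(0,1)$ and $v,\varphi\in\Hs^1$,
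$$
\|v\otimes\varphi-\varphi\otimes v\|_{L^2(\T^3\times\T^3)}\lesssim_k\alpha\|v\|_1\|\varphi\|_1+\alpha^{-m}o_k(v,\varphi).
$$
\end{proposition}

The left-hand side equals $\sqrt2\|v\|\|\varphi^\perp\|$, where $\varphi^\perp$ is the component of $\varphi$ orthogonal to $v$.

Proposition \ref{p:control} only concerns the event $\{\tau>T\}$. In this section we therefore let $u$ solve \eqref{eq:reg} with $F$ replaced by $\one_{\{t<\tau\}}F$. Then \eqref{eq:energy} still holds, and the nonlinear term is bounded in $\Hs^{-1}$. For $\varphi\in H$ with $\|\varphi\|\leq1$, put
$$
\varphi_t=J_{t,T}^*\varphi,\qquad\text{so that}\qquad J^*\varphi=\varphi_0,\quad(\A^*\varphi)_n(t)=\lb B_nu_t,\varphi_t\rb.
$$
Let $\varphi^\perp_t$ be the component of $\varphi_t$ orthogonal to $u_t$. Almost surely, for all such $\varphi$,
\begin{equation}
\label{eq:adjoint}
\|\varphi_0\|\lesssim\|\varphi_t\|\lesssim1\ \text{ for a.a.\ }t,\qquad\int_0^T\|\varphi_t\|_1^2\,\dd t\lesssim1.
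\end{equation}
The first bound follows from the cocycle identity. For the second, Duhamel's formula and Lemma \ref{l:energy} give $|\int_0^T\lb g_t,\varphi_t\rb\,\dd t|\lesssim\|g\|_{L^2\Hs^{-1}}$ for a countable dense set of deterministic $g$.

Given non-negative random functions $\mathfrak a(\varphi)$ and $\mathfrak b(\varphi)$, we write $\mathfrak a\preccurlyeq\mathfrak b$ if there are $m,C>0$ with the following property. For each $\alpha\in(0,1)$ there is a random variable $\Xi\geq0$ with $\E\Xi\leq C\alpha$ such that, a.s.\ on $\{\tau>T\}$,
$$
\mathfrak a(\varphi)\leq C\alpha^{-m}\mathfrak b(\varphi)+\Xi\qquad\text{for all }\|\varphi\|\leq1.
$$
It is essential that $\Xi$ does not depend on $\varphi$. The relation is additive on the left. It is also transitive, as one sees by using the second inequality with $\alpha^{m+1}$ in place of $\alpha$.

\subsection{Increments and martingale sums}
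For $\delta\in(0,1]$, we write $W^n_{t,t+\delta}=W^n_{t+\delta}-W^n_t$ and
$$
\|Z\|^2_{\LL^r}=\int_0^{(T-\delta)_+}\E\|Z(t)\|_r^2\,\dd t .
$$

\begin{lemma}[Increments]
\label{l:incr}
It holds that
\begin{equation}
\label{eq:uincr}
\E\int_0^T\|u\|^2_{1+s}\,\dd t\lesssim1,\qquad\|u_{t+\delta}-u_t\|_{\LL^0}\lesssim\delta^{1/2},\qquad\|u_{t+\delta}-u_t\|_{\LL^1}\lesssim\delta^{s/4}.
\end{equation}
If $t+\delta\leq T$, $y$ is $\F_t$-measurable and square integrable, and $y_r=J_{t,r}y$, then
\begin{gather}
\label{eq:yincr1}
\E\|y_\cdot-y\|^2_{\En(t,t+\delta)}\lesssim\delta\,\E\|y\|_1^2,\\
\label{eq:yincr2}
\E\|y_{t+\delta}-y\|^2\lesssim\E\int_t^{t+\delta}\|y_r\|_1^2\,\dd r\lesssim\delta^s\,\E\|y\|_s^2.
\end{gather}
\end{lemma}

\begin{proof}
For $\xi\in\R^3$ with $|\xi|\leq1$, the translate $u^\xi=u(\cdot+\xi)$ solves the equation with translated $\sigma_n$ and $f$. Since $F(u^\xi)-F(u)=b(u^\xi,z)+b(z,u)$ for $z=u^\xi-u$, Lemma \ref{l:energy} applies to $z$ with
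$$
\|z_0\|\lesssim|\xi|^{1/8},\qquad\|g\|_{-1}^2+\textstyle\sum_n\|G_n\|^2\lesssim|\xi|^{2\g}(1+\|u\|_1^2).
$$
Thus $\E\int_0^T\|u^\xi-u\|_1^2\,\dd t\lesssim|\xi|^{4s}$. Integration against $|\xi|^{-3-2s}$ gives the first bound in \eqref{eq:uincr}. Lemma \ref{l:energy}, applied to $r\mapsto u_r-u_t$, gives $\E\|u_{t+\delta}-u_t\|^2\lesssim\delta(1+\E\|u_t\|_1^2)$, and so the second bound. The third follows by interpolation. The same lemma, applied to $r\mapsto y_r-y$, gives \eqref{eq:yincr1}.

In particular, $\E\int_t^{t+\delta}\|y_r\|_1^2\,\dd r$ is bounded both by $C\E\|y\|^2$ and by $C\delta\E\|y\|_1^2$. Splitting $y$ at the frequency $\delta^{-1/2}$ gives the second inequality in \eqref{eq:yincr2}. For the first, note that $z_r=y_r-e^{(r-t)\Delta}y$ solves the heat equation with forcing $(L-\Delta-a)y_r$ and noise $B_ny_r$. So $\E\|z\|^2_{\En(t,t+\delta)}\lesssim\E\int_t^{t+\delta}\|y_r\|_1^2\,\dd r$. It remains to observe that
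$$
\|e^{\delta\Delta}y-y\|^2\leq\|y\|^2-\|e^{\delta\Delta}y\|^2=2\int_t^{t+\delta}\|y_r-z_r\|_1^2\,\dd r.\qedhere
$$
\end{proof}

Although $J_{t,T}$ depends on the future, it preserves the cancellations of a martingale.

\begin{lemma}[Martingale sums]
\label{l:mart}
Let $0\leq t_0<\dots<t_n\leq T$. Let $\mathfrak m_j\in L^2(\Omega;H)$ be $\F_{t_{j+1}}$-measurable with $\E_{t_j}\mathfrak m_j=0$. Then
$$
\E\Big\|\sum_{j<n}J_{t_{j+1},T}\,\mathfrak m_j\Big\|^2\lesssim\sum_{j<n}\E\|\mathfrak m_j\|^2.
$$
\end{lemma}

\begin{proof}
Put $J_j=J_{t_j,t_{j+1}}$, $z_0=0$ and $z_{j+1}=J_jz_j+\mathfrak m_j$. The sum equals $J_{t_n,T}z_n$. Since $\E\lb z_j,\mathfrak m_j\rb=0$, Young's inequality and \eqref{eq:yincr2} give
\begin{align*}
\E\|z_{j+1}\|^2&=\E\|J_jz_j\|^2+2\E\lb J_jz_j-z_j,\mathfrak m_j\rb+\E\|\mathfrak m_j\|^2\\
&\leq\E\|J_jz_j\|^2+\E\int_{t_j}^{t_{j+1}}\|J_{t_j,r}z_j\|_1^2\,\dd r+C\,\E\|\mathfrak m_j\|^2.
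\end{align*}
By the differential inequality in Lemma \ref{l:energy}, the first two terms add up to at most $e^{C(t_{j+1}-t_j)}\E\|z_j\|^2$. The claim follows by iteration.
\end{proof}

\subsection{A Norris-type lemma for rough noise}
Let $\ell=k_0+k_1+2$, and set
$$
\Ob_d(\varphi)=\sum_{n_1,\dots,n_d\geq1}(n_1\cdots n_d)^{-\ell}\int_0^T\big|\lb B[e_{n_1},\dots,e_{n_d}]u_t,\varphi_t\rb\big|\,\dd t .
$$

\begin{lemma}[Generation of commutators]
\label{l:Norris}
For $d\leq5$, it holds that $\Ob_{d+1}\preccurlyeq\Ob_d$.
\end{lemma}

\begin{proof}
Let $A=B[e_{n_1},\dots,e_{n_d}]$, $\sigma=e_{n_{d+1}}$ and $A'=[A,B_\sigma]$. Write $\sigma=\sum_nh_n\sigma_n$ as in Assumption \ref{ass:noise}\eqref{it:nondeg}. Put $\beta=s/6$ and $V_A(t)=J_{t,T}Au_t$. Then $\lb Au_t,\varphi_t\rb=\lb V_A(t),\varphi\rb$, and
\begin{equation}
\label{eq:VZ}
V_A(t+\delta)-V_A(t)=J_{t+\delta,T}Z_A(t),\qquad Z_A(t)=Au_{t+\delta}-J_{t,t+\delta}Au_t.
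\end{equation}
We will recover $V_{A'}$ by correlating these increments with the noise.

\smallskip
\emph{Step 1: It holds that $\|Z_A\|_{\LL^0}\lesssim|A|\delta^\beta$, likewise for $A'$, and}
\begin{equation}
\label{eq:expansion}
Z_A(t)=\sum_n[A,B_n]u_t\,W^n_{t,t+\delta}+\varrho(t),\qquad\|\varrho\|_{\LL^{-1}}\lesssim|A|\delta^{1/2+\beta}.
\end{equation}
Put $y=Au_t$ and $y_r=J_{t,r}y$, so that $Z_A=A(u_{t+\delta}-u_t)-(y_{t+\delta}-y)$. The first bound follows from \eqref{eq:uincr} and \eqref{eq:yincr2}.

Let $D(t)$ be the integral of the drift of $u$ over $[t,t+\delta]$. Then $\|D\|_{\LL^{-1}}\lesssim\delta$, and also $D=u_{t+\delta}-u_t-\sum_n\int_t^{t+\delta}B_nu\,\dd W^n$. Use the first fact for $\Pi_ND$, and the second, together with \eqref{eq:B} and \eqref{eq:uincr}, for $(I-\Pi_N)D$. With $N=\delta^{-1/(2+s)}$ we get
$$
\|D\|_{\LL^0}\lesssim N\delta+N^{-1-s}+N^{-s}\delta^{1/2}\lesssim\delta^{1/2+\beta}.
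$$
By \eqref{eq:uincr}, the same bound holds for $\sum_n\int_t^{t+\delta}B_n(u_r-u_t)\,\dd W^n_r$. Hence it holds for $u_{t+\delta}-u_t-\sum_nB_nu_tW^n_{t,t+\delta}$. Next, \eqref{eq:lin} and \eqref{eq:yincr2} give
\begin{align*}
\E\Big\|y_{t+\delta}-y-\sum_nB_ny\,W^n_{t,t+\delta}\Big\|_{-1}^2&\lesssim\E\int_t^{t+\delta}\big(\delta\|y_r\|_1^2+\|y_r-y\|^2\big)\,\dd r\\
&\lesssim\delta^{1+s}|A|^2\,\E\|u_t\|_{1+s}^2.
\end{align*}
These two expansions prove \eqref{eq:expansion}.

\smallskip
\emph{Step 2: Let $\Lambda=\|h\|_{\ell^2}|A|+|A'|$. For each interval $I\subseteq(0,T)$ there is $\Xi_I\geq0$ with $\E\Xi_I\lesssim\Lambda\delta^\beta$ such that, for all $\|\varphi\|\leq1$,}
\begin{equation}
\label{eq:interval}
\Big|\int_I\lb V_{A'},\varphi\rb\,\dd t\Big|\leq C\|h\|_{\ell^2}\,\delta^{-1/2}\int_0^T|\lb V_A,\varphi\rb|\,\dd t+\Xi_I.
\end{equation}
By \eqref{eq:energy}, the part of $I$ beyond $T-\delta$ contributes at most $C|A'|\delta^{1/2}$. So we may assume that $I\subseteq(0,T-\delta)$. Set
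$$
\xi(t)=\operatorname{sgn}\Big(\sum_nh_nW^n_{t,t+\delta}\Big),\qquad\lambda=\frac{\sqrt{2\delta/\pi}}{\|h\|_{\ell^2}},
$$
so that $\E_t[\xi(t)W^n_{t,t+\delta}]=\lambda h_n$. By \eqref{eq:expansion},
$$
\xi Z_A=\lambda A'u_t+\E_t[\xi\varrho]+\mathfrak m(t),\qquad\text{where }\ \mathfrak m(t)=\xi Z_A-\E_t[\xi Z_A].
$$
All terms take values in $H$. We apply $J_{t+\delta,T}$, integrate over $I$, and estimate the three resulting terms in $L^2(\Omega;H)$.
\begin{itemize}
\item We have $J_{t+\delta,T}A'u_t-V_{A'}(t)=J_{t+\delta,T}(A'u_t-J_{t,t+\delta}A'u_t)$. By \eqref{eq:yincr2}, the first term differs from $\lambda\int_IV_{A'}\,\dd t$ by at most $C\lambda|A'|\delta^\beta$.
\item The second term is the value at $T$ of the solution of \eqref{eq:lin} whose forcing at time $t+\delta$ is $\one_I(t)\E_t[\xi\varrho]$. By Lemma \ref{l:energy}, it is at most $C\|\varrho\|_{\LL^{-1}}\lesssim|A|\delta^{1/2+\beta}$.
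\item The third term equals $\int_0^\delta\sum_j\one_I(t_j)J_{t_{j+1},T}\,\mathfrak m(t_j)\,\dd t_0$, where $t_j=t_0+j\delta$. By Lemma \ref{l:mart} and the Cauchy-Schwarz inequality in $t_0$, it is at most $C\delta^{1/2}\|\mathfrak m\|_{\LL^0}\lesssim|A|\delta^{1/2+\beta}$.
\end{itemize}
By \eqref{eq:VZ}, it follows that $\int_IV_{A'}\,\dd t$ and $\lambda^{-1}\int_I\xi(t)(V_A(t+\delta)-V_A(t))\,\dd t$ differ by at most $C\Lambda\delta^\beta$ in $L^2(\Omega;H)$. Let $\Xi_I$ be the $H$-norm of this difference. Since $|\xi|\leq1$, we obtain \eqref{eq:interval}.

\smallskip
\emph{Step 3: Conclusion.}
Divide $(0,T)$ into $N$ equal intervals $I$. Then
$$
\int_0^T|\lb V_{A'},\varphi\rb|\,\dd t\leq\sum_I\Big|\int_I\lb V_{A'},\varphi\rb\,\dd t\Big|+\sum_I\frac1{|I|}\int_I\int_I\|V_{A'}(t)-V_{A'}(t')\|\,\dd t\,\dd t'.
$$
By \eqref{eq:VZ} and Step 1, the last sum has expectation at most $C|A'|N^{-\beta}$. With $\delta=N^{-2/\beta}$ in \eqref{eq:interval}, we find
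$$
\int_0^T|\lb V_{A'},\varphi\rb|\,\dd t\leq C\|h\|_{\ell^2}N^{1+1/\beta}\int_0^T|\lb V_A,\varphi\rb|\,\dd t+\Xi,\qquad\E\Xi\lesssim\Lambda N^{-\beta}.
$$
By Assumption \ref{ass:noise} and \eqref{eq:orderone}, $\|h\|_{\ell^2}\lesssim n_{d+1}^{\ell-2}$ and $\Lambda\lesssim(n_1\cdots n_{d+1})^{\ell-2}$. Multiply by the weights, sum, and take $N=\lceil\alpha^{-1/\beta}\rceil$.
\end{proof}

\subsection{The radial direction}
The noise cannot change the energy directly. It can, however, change the rate at which energy is dissipated and injected. For $A=e_i\otimes e_j-e_j\otimes e_i$, viewed as a skew-symmetric operator on $H$, set
$$
\Theta_A(z)=\lb2\Delta z+f,Az\rb.
$$
This is a polynomial in two Fourier coefficients of $z$. The next lemma uses a one-step Gaussian approximation, in the manner of \cite{DR14}.

\begin{lemma}[Small-ball estimate]
\label{l:smallball}
There is a finite family $\Theta=(\Theta_A)_A$, depending only on $K$, $f$ and the noise, such that
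$$
\E\,\big|\{t\in(0,T\wedge\tau):|\Theta(u_t)|\leq\lambda\}\big|\lesssim\lambda^{1/3}\qquad\text{for all }\lambda\in(0,1).
$$
\end{lemma}

\begin{proof}
Let $z\in H\setminus\{0\}$, and suppose that $\Theta_A(z)=0$ and $D\Theta_A(z)B_nz=0$ for all $A$ and $n$. The first condition means that $2\Delta z+f=\mu z$ for some $\mu\in\R$. Consequently $D\Theta_A(z)w=\lb(2\Delta-\mu)w,Az\rb$. By Assumption \ref{ass:noise}\eqref{it:nondeg}, the second condition then gives $(2\Delta-\mu)B_\sigma z\in\R z$ for all smooth $\sigma\in H$. This contradicts Lemma \ref{l:rank}.

The closure of $\U$ in $H$ is compact and does not contain $0$. So there are a finite family $\Theta$ and $c_1>0$ such that
$$
|\Theta(z)|+\|Q(z)\|_{\ell^2}\geq c_1\ \text{ on }\U,\qquad\text{where }\ Q(z)=(D\Theta(z)B_nz)_n.
$$
By \eqref{eq:B}, $Q$ is bounded and Lipschitz on bounded subsets of $H$. The It\^o process $\Theta(u_t)$ has diffusion coefficient $Q(u_t)$, and its drift is bounded by $C(1+\|u_t\|_1)$. By \eqref{eq:uincr},
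$$
\Theta(u_{t+\delta})=\Theta(u_t)+\sum_nQ_n(u_t)W^n_{t,t+\delta}+\varrho(t),\qquad\int_0^{(T-\delta)_+}\E|\varrho|^2\,\dd t\lesssim\delta^2.
$$
Given $\F_t$, the sum of the first two terms is Gaussian. On $\{t<\tau\}$, it has modulus at most $2\delta^{3/4}$ with conditional probability at most $C\delta^{1/4}$. Indeed, if $\|Q(u_t)\|_{\ell^2}\geq c_1/2$, then one of its components has variance $\gtrsim\delta$. Otherwise $|\Theta(u_t)|\geq c_1/2$, and Chebyshev's inequality applies. Hence, for $\lambda=\delta^{3/4}$, the expectation in the statement is at most $\delta+C\delta^{1/4}+C\delta^{1/2}\lesssim\lambda^{1/3}$.
\end{proof}

\begin{lemma}[Radial direction]
\label{l:radial}
It holds that $T\|\varphi_0\|\preccurlyeq\int_0^T\|\varphi_t^\perp\|\,\dd t$.
\end{lemma}

\begin{proof}
Let $A$ belong to the finite family. Put $y=Au_t$ and $y_r=J_{t,r}y$. Then $\|y\|_2\lesssim1$ and $\lb y,u_t\rb=0$. In $\dd\lb y_r,u_r\rb$, the noise terms cancel by skew-symmetry. The nonlinear terms cancel as well, since their sum is a derivative of $\lb F(u),u\rb\equiv0$. Thus
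$$
\lb y_{t+\delta},u_{t+\delta}\rb=\int_t^{t+\delta}\lb2\Delta u_r+f,y_r\rb\,\dd r=\delta\,\Theta_A(u_t)+\varrho_A(t),
$$
where
$$
|\varrho_A(t)|\lesssim\int_t^{t+\delta}\big[(1+\|u_r\|_{1+s})\|y_r-y\|_{1-s}+\|u_r-u_t\|\big]\,\dd r.
$$
By \eqref{eq:yincr1} and interpolation, $\E\int_t^{t+\delta}\|y_r-y\|_{1-s}^2\,\dd r\lesssim\delta^{1+s}$. Together with \eqref{eq:uincr}, this gives $\E\int_0^{(T-\delta)_+}|\varrho_A|\,\dd t\lesssim\delta^{1+s/2}$.

On $\{\tau>T\}$, write $\varphi_t=c_tu_t+\varphi_t^\perp$, where $|c_t|\lesssim1$. The cocycle identity gives $\lb y_{t+\delta},\varphi_{t+\delta}\rb=\lb y,\varphi_t\rb=\lb y,\varphi_t^\perp\rb$. Therefore
$$
\delta\,|\Theta(u_t)|\,|c_{t+\delta}|\lesssim\|\varphi^\perp_t\|+\|\varphi^\perp_{t+\delta}\|+\textstyle\sum_A|\varrho_A(t)|.
$$
If $t<T-\delta$ and $|\Theta(u_t)|>\lambda$, we combine this with $\|\varphi_0\|\lesssim|c_{t+\delta}|+\|\varphi^\perp_{t+\delta}\|$, which follows from \eqref{eq:adjoint}. For the remaining $t$ we use $\|\varphi_0\|\lesssim1$. Integrating over $(0,T)$ and using Lemma \ref{l:smallball}, we obtain
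$$
T\|\varphi_0\|\leq\frac C{\lambda\delta}\int_0^T\|\varphi^\perp_t\|\,\dd t+\Xi,\qquad\E\Xi\lesssim\lambda^{-1}\delta^{s/2}+\lambda^{1/3}+\delta,
$$
with $\Xi$ independent of $\varphi$. Take $\lambda=\alpha^3$ and $\delta=\alpha^{8/s}$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{p:control}]
Let $k=3\ell$, so that $|\lb\sigma,e_n\rb|\lesssim n^{-\ell}\|\sigma\|_{C^k}$. Expanding each $\sigma^i$ in the basis, we get $\int_0^To_k(u_t,\varphi_t)\,\dd t\lesssim\sum_{d\leq6}\Ob_d(\varphi)$. On $\{\tau>T\}$ we have $\|u_t\|>1/K$. Thus Proposition \ref{p:algebra}, \eqref{eq:energy} and \eqref{eq:adjoint} give $\int_0^T\|\varphi^\perp_t\|\,\dd t\preccurlyeq\sum_{d\leq6}\Ob_d$. Moreover, $\Ob_1(\varphi)\lesssim\|\A^*\varphi\|$ by Assumption \ref{ass:noise}\eqref{it:nondeg}. With Lemmas \ref{l:radial} and \ref{l:Norris}, we conclude that
$$
T\|J^*\varphi\|\preccurlyeq\int_0^T\|\varphi_t^\perp\|\,\dd t\preccurlyeq\sum_{d\leq6}\Ob_d\preccurlyeq\Ob_1\preccurlyeq\|\A^*\varphi\|.
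$$
Use this with $\alpha=T^3$. Then $\P(\Xi>T^2)\lesssim T$, and on $\{\tau>T,\ \Xi\leq T^2\}$ we have, for some $m\geq1$,
$$
\|J^*\varphi\|\leq CT^{-m}\|\A^*\varphi\|+T\|\varphi\|\qquad\text{for all }\varphi\in H.
$$
The right-hand side is the support function of the weakly compact convex set $\{\A h+z:\|h\|\leq CT^{-m},\ \|z\|\leq T\}$. By the Hahn-Banach theorem, this set contains $-J\rho$ whenever $\|\rho\|\leq1$.
\end{proof}

\section{Pressure and commutators -- Proof of Proposition \ref{p:algebra}}
\label{s:pressure}
In this section $x,y$ denote points of $\T^3$. Operators act on complex vector fields, which need not be divergence-free, and $\lb\cdot,\cdot\rb$ is bilinear. Define
$$
\llbracket C,D\rrbracket=C\p D-D\p C,\qquad\text{so that}\qquad\p\llbracket C,D\rrbracket=[\p C,\p D].
$$
For a constant diagonal matrix $S$, an index $j\in\{1,2,3\}$ and a smooth function $\psi$, set
$$
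\Tr(S,j,\psi)w=S\big((\mathsf e_j\times\nabla\psi)\cdot\nabla\big)w.
$$
These operators and their $\llbracket\cdot,\cdot\rrbracket$-brackets are skew-symmetric. Moreover, $\p\Tr(I,j,\psi)=B_\sigma$ with $\sigma=\mathsf e_j\times\nabla\psi$. We first produce the operators $\Tr(\mathsf E_i,j,\psi)$, which transport a single component. We then take the bracket of two of them with disjoint supports.

\subsection{Transport of a single component}

\begin{lemma}[High-frequency brackets]
\label{l:WKB}
Let $S,S'$ be diagonal, $N\in2\pi\N$, and
$$
\Tr_1=\Tr(S,1,N^{-1}e^{\im Nx_3}\psi),\qquad\Tr_2=\Tr(S',2,N^{-1}e^{-\im Nx_3}\chi).
$$
For $q\in\{0,1\}$,
$$
\big\|\llbracket\Tr_1,\Tr_2\rrbracket-\Tr\big(SS'(I-\mathsf E_3),3,\psi\chi\big)\big\|_{H^{q+3}\to H^q}\lesssim_{S,S'}N^{-1}\|\psi\|_{C^5}\|\chi\|_{C^5}.
$$
The same holds after a cyclic permutation of the indices.
\end{lemma}

\begin{proof}
The two transport fields are $e^{\im Nx_3}v_1$ and $e^{-\im Nx_3}v_2$, where
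$$
v_1=-\im\psi\,\mathsf e_2+N^{-1}\mathsf e_1\times\nabla\psi,\qquad v_2=-\im\chi\,\mathsf e_1+N^{-1}\mathsf e_2\times\nabla\chi.
$$
Writing $\Tr_1$ in divergence form, we get
$$
\Tr_1\p\Tr_2w=S\sum_a\partial_a\big(v_1^a\,\p_NS'(v_2\cdot\nabla)w\big),\qquad\p_N=e^{\im Nx_3}\,\p\,e^{-\im Nx_3}.
$$
The symbol of $\p_N$ at $\xi$ differs from $I-\mathsf E_3$ by at most $C|\xi|/N$. Up to the stated error, $\Tr_1\p\Tr_2w$ therefore equals $-SS'(I-\mathsf E_3)\partial_2(\psi\chi\,\partial_1w)$. In the same way, $\Tr_2\p\Tr_1w$ equals $-SS'(I-\mathsf E_3)\partial_1(\psi\chi\,\partial_2w)$. In the difference, the second derivatives of $w$ cancel, and $\partial_1(\psi\chi)\partial_2-\partial_2(\psi\chi)\partial_1=(\mathsf e_3\times\nabla(\psi\chi))\cdot\nabla$.
\end{proof}

Let $r>0$ be a small parameter. We call an $r$-dependent smooth function \emph{moderate} if each of its $C^j$-norms is bounded by a constant times a power of $1/r$. An $r$-dependent operator is \emph{admissible at $x_0$ of length $d$} if it is a sum of a bounded number of iterated $\llbracket\cdot,\cdot\rrbracket$-brackets, each of at most $d$ operators $\Tr(I,j,\psi')$ with $\psi'$ moderate and supported in the ball $\mathrm B(x_0,2r)$. By translation invariance, all bounds below are uniform in $x_0$.

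\begin{lemma}[Approximation by admissible operators]
\label{l:admissible}
Let $\psi$ be moderate and supported in $\mathrm B(x_0,r)$. For all $i,j\in\{1,2,3\}$ and $n>0$, there is an operator $C$, admissible at $x_0$ of length three, with
$$
\|C-\Tr(\mathsf E_i,j,\psi)\|_{H^4\to L^2}\lesssim r^n.
$$
\end{lemma}

\begin{proof}
Let $\chi$ be moderate, supported in $\mathrm B(x_0,2r)$, and equal to one on $\mathrm B(x_0,r)$. In Lemma \ref{l:WKB} we always take $N$ comparable to a large power of $1/r$, so that all functions remain moderate.

We have $\Tr(\mathsf E_j,j,\psi)=\Tr(I,j,\psi)-\Tr(I-\mathsf E_j,j,\psi)$. So Lemma \ref{l:WKB} with $S=S'=I$ settles the case $i=j$, with length two. The error is smaller than any prescribed power of $r$, both from $H^3$ to $L^2$ and from $H^4$ to $H^1$.

For $(i,j)=(1,3)$, Lemma \ref{l:WKB} with $S=\mathsf E_1$ and $S'=I$ approximates $\Tr(\mathsf E_1,3,\psi)$ by $\llbracket\Tr_1,\Tr_2\rrbracket$ within $O(r^n)$. Here $\Tr_1$ is covered by the case $i=j$, and $\Tr_2$ is a first-order operator with moderate coefficients. Replacing $\Tr_1$ by a sufficiently accurate approximation changes the bracket by $O(r^n)$. For $(i,j)=(2,3)$, take $S=I$ and $S'=\mathsf E_2$, and exchange $\psi$ and $\chi$. The remaining cases follow by cyclic permutation.
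\end{proof}

\subsection{Non-degeneracy of the pressure kernel}
Let $\Gamma$ be the Green function of $\T^3$, so that $\Delta\Gamma=\delta_0-1$. Off the diagonal, $\q=I-\p$ has the kernel $\nabla^2\Gamma(x-y)$.

\begin{lemma}[Sublevel sets]
\label{l:sublevel}
Let $p,q\in\{1,2,3\}$ and $M=\nabla^2\partial_p\partial_q\Gamma$. There is $\nu\in(0,1)$ such that $|\{x\in\T^3:|\det M(x)|<\lambda\}|\lesssim\lambda^\nu$ for all $\lambda\in(0,1)$.
\end{lemma}

\begin{proof}
The function $\Gamma$ is real-analytic on $\T^3\setminus\{0\}$, and $\Gamma+(4\pi|x|)^{-1}$ is real-analytic near $0$. In polar coordinates, $\rho^{15}\det M(\rho\omega)$ therefore extends analytically across $\rho=0$. Its value there is $\det\nabla^2g(\omega)$, where $g=-\partial_p\partial_q(4\pi|x|)^{-1}$.

The function $g$ is homogeneous of degree $-3$, and it has a positive maximum on the unit sphere. At a maximum point, $\nabla^2g$ is block diagonal. Its radial entry is $12g$, and its tangential block is at most $-3g$ times the identity. So the determinant does not vanish there, and neither of our two analytic functions is identically zero. By the Weierstrass preparation theorem, the sublevel sets of a non-trivial analytic function satisfy a power bound on compact sets. Apply this in polar coordinates near $0$, and directly elsewhere.
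\end{proof}

For $3\times3$ matrices $M$ and $Z$, let $(\Lambda_MZ)_{ij}=\sum\epsilon_{iab}\epsilon_{jcd}M_{ac}Z_{bd}$, where $\epsilon$ is the Levi-Civita symbol. This is the derivative at $M$, in the direction $Z$, of the cofactor map. If $M$ is invertible, differentiating $\det(M)M^{-\top}$ gives
$$
\Lambda_MZ=\det(M)\,M^{-\top}\big[\operatorname{tr}(M^{-1}Z)I-(M^{-1}Z)^\top\big].
$$
Since $Z\mapsto\operatorname{tr}(Z)I-Z^\top$ is invertible, it follows that
\begin{equation}
\label{eq:cof}
|Z|\lesssim\frac{|M|^2}{|\det M|}\,|\Lambda_MZ|.
\end{equation}

\subsection{Brackets with disjoint supports}

\begin{proof}[Proof of Proposition \ref{p:algebra}]
We may assume that $\|v\|_1=\|\varphi\|_1=1$ and that $\alpha$ is small. Write $o=o_k(v,\varphi)$ and
$$
\Psi(x,y)=v(x)\otimes\varphi(y)-\varphi(x)\otimes v(y).
$$
Fix $p,q$, let $M$ be as in Lemma \ref{l:sublevel}, and set $Z_{bd}=\partial_{x_b}\partial_{y_d}\Psi^{pq}$. Then $\|Z\|_{L^2}\lesssim1$. Let $\psi_r$ be an even standard mollifier supported in $\mathrm B(0,r)$. For points with $|x_0-y_0|\geq7r$, put $\psi=\psi_r(\cdot-x_0)$ and $\psi'=\psi_r(\cdot-y_0)$.

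\smallskip
\emph{Step 1: There is $m_1=m_1(k)$ such that}
\begin{equation}
\label{eq:local}
\Big|\iint\psi(x)\psi'(y)\,\Lambda_{M(x-y)}Z(x,y)\,\dd x\,\dd y\Big|\lesssim r+r^{-m_1}o.
\end{equation}
Let $\zeta,\zeta'$ be moderate cutoffs, equal to one on the balls of radius $2r$ around $x_0,y_0$, and supported in those of radius $3r$. The kernel $\mathcal K(x,y)=\zeta(x)\zeta'(y)\nabla^2\Gamma(x-y)$ is smooth and moderate, uniformly in $x_0,y_0$. Let $\Tr=\Tr(\mathsf E_p,i,\psi)$ and $\Tr'=\Tr(\mathsf E_q,j,\psi')$, and let $C,C'$ be their approximations from Lemma \ref{l:admissible}. If $n$ is large enough, then
\begin{equation}
\label{eq:kernelapprox}
\|(C\otimes C'-\Tr\otimes\Tr')\mathcal K\|_{L^2(\T^3\times\T^3)}\lesssim r.
\end{equation}
We have $C=\zeta C\zeta$ and $C'=\zeta'C'\zeta'$. So $CC'=C'C=0$, and only the pressure contributes to the bracket: $\llbracket C,C'\rrbracket=C'\q C-C\q C'$. By skew-symmetry,
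$$
\lb\llbracket C,C'\rrbracket v,\varphi\rb=\lb\q C'v,C\varphi\rb-\lb\q Cv,C'\varphi\rb=-\lb(C\otimes C')\mathcal K,\Psi\rb.
$$
We have computed with smooth $v,\varphi$. The equality of the outer terms extends to $\Hs^1$ by density.

By the Jacobi identity and multilinearity, $\p\llbracket C,C'\rrbracket$ is a linear combination, with bounded coefficients, of a bounded number of operators $B[\sigma^1,\dots,\sigma^d]$ with $d\leq6$ and real moderate $\sigma^i$. So the left-hand side is at most $Cr^{-m_1}o$ in modulus. By \eqref{eq:kernelapprox}, $|\lb\mathcal K,(\Tr\otimes\Tr')\Psi\rb|\lesssim r+r^{-m_1}o$. Finally,
$$
\lb\mathcal K,(\Tr\otimes\Tr')\Psi\rb=\sum_{a,b,c,d}\iint\partial_p\partial_q\Gamma(x-y)\,\epsilon_{iab}\epsilon_{jcd}\,\partial_a\psi(x)\,\partial_c\psi'(y)\,Z_{bd}\,\dd x\,\dd y.
$$
Integrate by parts in $x_a$ and $y_c$. The terms in which $Z$ is differentiated vanish by the antisymmetry of $\epsilon$. What remains is $-\iint\psi\psi'(\Lambda_{M(x-y)}Z)_{ij}$. This proves \eqref{eq:local}.

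\smallskip
\emph{Step 2: Conclusion.}
Denote by $Z_r$ and $|Z|_r$ the convolutions of $Z$ and $|Z|$ with $\psi_r\otimes\psi_r$. Put $\lambda=r^{1/18}$, which exceeds $7r$ for small $r$. Suppose that
$$
|x_0-y_0|\geq\lambda\qquad\text{and}\qquad|\det M(x_0-y_0)|\geq\lambda.
$$
On the support of the integrand in \eqref{eq:local}, we have $|M|\lesssim\lambda^{-5}$ and $|\nabla M|\lesssim\lambda^{-6}$. Freezing $M$ at $x_0-y_0$ and using \eqref{eq:cof}, we obtain
$$
|Z_r(x_0,y_0)|\lesssim\lambda^{-17}\big(r|Z|_r(x_0,y_0)+r+r^{-m_1}o\big).
$$
By Lemma \ref{l:sublevel}, the remaining pairs $(x_0,y_0)$ form a set of measure at most $C\lambda^\nu$. On that set we use $\|Z_r\|_{L^2}\lesssim1$. Altogether,
$$
\|Z_r\|_{L^1}\lesssim r^{\nu/36}+r^{-m_1-1}o.
$$
The function $\Psi$ has zero mean in each variable. For $|\xi|,|\xi'|\leq N$, it follows that
$$
|\widehat{\Psi^{pq}}(\xi,\xi')|\leq|\widehat Z(\xi,\xi')|\leq\|Z_r\|_{L^1}+CrN.
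$$
There are at most $CN^6$ such modes, and $\|\Psi\|_{H^1}\lesssim1$. Hence
$$
\|\Psi^{pq}\|_{L^2}\lesssim N^{-1}+N^3\big(r^{\nu/36}+rN+r^{-m_1-1}o\big).
$$
Choose $N=1/\alpha$ and $r=\alpha^{144/\nu}$, and sum over $p$ and $q$.
\end{proof}

\end{document}
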